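\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\title{Prescribed Lyapunov exponents of Anosov diffeomorphisms of $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the isotopy class of any hyperbolic automorphism of $\T^d$ we construct volume preserving Anosov diffeomorphisms with any simple Lyapunov spectrum that has the same index as the automorphism and smaller entropy. On $\T^3$ we determine all the spectra that occur, and find that a double exponent must be an exponent of the linearization. This answers the strong flexibility problem of Bochi, Katok and Rodriguez Hertz, and disproves their weak flexibility conjecture for Anosov diffeomorphisms.
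\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Katok's flexibility program asks whether dynamical invariants take all the values allowed by the known general restrictions. The Lyapunov exponents of volume preserving Anosov diffeomorphisms are a basic test case. Let $f:\T^d\to\T^d$ be such a diffeomorphism, of class at least $C^2$, and let $\lambda(f)=(\lambda_1(f)\ge\dots\ge\lambda_d(f))$ be its spectrum with respect to the volume $m$. The linearization of $f$ is a hyperbolic matrix $L\in\GL(d,\Z)$, and both have the same number $u$ of positive exponents, called the index. By Pesin's formula and the variational principle,
\begin{equation}\label{entropy}
\lambda_1(f)+\dots+\lambda_u(f)\le \htop(L)=\lambda_1(L)+\dots+\lambda_u(L).
\end{equation}

J. Bochi, A. Katok and F. Rodriguez Hertz asked whether every list of nonzero numbers with sum zero and index $u$ which satisfies \eqref{entropy} is the spectrum of a volume preserving Anosov diffeomorphism homotopic to $L$ \cite[Problem 1.3]{BKRH}. They also conjectured that every list of nonzero numbers with sum zero occurs if the homotopy class is left free \cite[Conjecture 1.4]{BKRH}.

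We show that the answer to the problem is positive on the whole interior of the allowed region, for every $L$ and in every dimension. On the boundary there is a further obstruction, which we determine completely on $\T^3$.

\begin{teo}\label{teo1}
Let $L\in\GL(d,\Z)$ be hyperbolic of index $u$, and let
$$\xi_1>\dots>\xi_u>0>\xi_{u+1}>\dots>\xi_d,\qquad \sum_{i=1}^d\xi_i=0,\qquad \sum_{i=1}^u\xi_i<\htop(L).$$
Then there is a $C^\infty$ volume preserving Anosov diffeomorphism $f$ isotopic to $L$ with $\lambda(f)=\xi$. If $u=1$ or $u=d-1$, the same holds when $\sum_{i\le u}\xi_i=\htop(L)$.
\end{teo}

On $\T^3$ we may assume that the index is two, by passing to inverses.

\begin{teo}\label{teo2}
Let $L\in\GL(3,\Z)$ be hyperbolic of index $2$, and let $\xi_1\ge\xi_2>0>\xi_3$ have sum zero. There is a $C^2$ volume preserving Anosov diffeomorphism homotopic to $L$ with spectrum $\xi$ if and only if
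$$\xi_1+\xi_2\le\htop(L)\qquad\text{and}\qquad \big(\ \xi_1>\xi_2\quad\text{or}\quad \xi_1=\xi_2=\lambda_2(L)\ \big).$$
In this case it can be taken of class $C^\infty$.
\end{teo}

\begin{cor}
If $(a,a,-2a)$ is the spectrum of a $C^2$ volume preserving Anosov diffeomorphism of $\T^3$, then $e^a$ is algebraic. In particular $(1,1,-2)$ does not occur, and \cite[Conjecture 1.4]{BKRH} is false.
\end{cor}

Let us compare with earlier work. For $L$ with simple spectrum, \cite{BKRH} realizes the simple lists of index $u$ satisfying $\xi_1+\dots+\xi_j<\lambda_1(L)+\dots+\lambda_j(L)$ for \emph{every} $j<d$, with equalities allowed on $\T^3$. P. Carrasco and R. Saghin \cite{CS} gave the first examples with $\lambda_1(f)$ larger than the top exponent of the linearization. They work in the homotopy class of a high power of an automorphism, and their method gains at most two thirds of the weak unstable exponent. They doubted that $\lambda_1$ could be raised in every homotopy class, or brought close to the entropy of the linearization. On $\T^3$ with index two, Theorem \ref{teo1} does both. As for Theorem \ref{teo2}, related rigidity results start from hypotheses on all periodic orbits \cite{KS,DG}, on fiber bunching \cite{KS2}, or on joint integrability \cite{GS}. We assume only that two exponents of the volume coincide.

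Our results leave part of the boundary undecided in higher dimension.

{\bf Question 1:} For $d\ge4$, which lists with a repeated entry occur? For $2\le u\le d-2$, which lists with equality in \eqref{entropy} occur?

The starting point of the construction is the idea of G. Ponce and A. Tahzibi \cite{PT}. They observed that a strongly dominated automorphism leaves room in its cones for a Baraviera--Bonatti perturbation \cite{BB} of definite size, tangent to an invariant plane. This moves an exponent by a definite amount, and an exact value is then reached by continuity. We find the room in the power $L^N$, which acts along a tower of height $N$. Towers, and a topological argument with several parameters, were used for this purpose in \cite{BKRH}. Here we use all of the room, so the perturbation is exponentially large in $N$. It is built by volume preserving convex integration in the manner of S. M\"uller and V. \v Sver\'ak \cite{MS}. Products of shears with prescribed derivative on most of the torus also appear in the work of M. Andersson on endomorphisms \cite{An}.

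Such a perturbation need not preserve any domination inside the stable and unstable bundles, so consecutive passages through the tower could cancel each other. We prevent this with a second, rapidly oscillating perturbation. As in \cite{BC,CS}, we estimate exponents by iterating vector fields along unstable leaves. In the absence of bunching there is no uniform Lipschitz bound for these fields. We show instead that they are close to polynomials most of the time, a use of high smoothness in the spirit of Y. Yomdin \cite{Yo}. The same fact gives continuity of the exponents along our family.

The obstruction in Theorem \ref{teo2} comes from the invariance principle \cite{Le,AV}, with nonuniform holonomies as in \cite{Vi}. It produces a conformal structure or a line field, the alternative found in \cite{KS2}. The two cases are related to \cite{KS} and \cite{GS} respectively, and we give direct proofs of both.

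\section{Preliminaries}

We write $\R^d=E^u\oplus E^s$ for the splitting of $L$ and $v=v^u+v^s$. No nonzero integer covector vanishes on $E^u$ or on $E^s$, since its forward or backward iterates would tend to zero.

Let $f$ be a $C^2$ volume preserving Anosov diffeomorphism of $\T^d$ homotopic to $L$, with bundles $E^u_f,E^s_f$. We use the following standard facts (see \cite{BP,HPS,KH}).

\begin{itemize}
\item[(F1)] The volume is ergodic. Let $A$ be a continuous linear cocycle over $f$, and write $\chi(x,w)=\lim\frac1n\log|A^n(x)w|$. The unit covector $\ell_{n,x}$ dual to the most expanded direction of $A^n(x)$ satisfies $|A^n(x)w|\ge\|A^n(x)\|\,|\ell_{n,x}(w)|$. If the top exponent is simple, then for almost every $x$ these covectors converge up to sign to some $\ell_x$, and the vectors of $\ker\ell_x$ grow at most with the second exponent.
\item[(F2)] Each unstable leaf carries a measure $\nu$, defined up to a factor, with a continuous density $\rho$ given by
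$$\rho(y)/\rho(x)=\lim_n J_n(f^{-n}x)/J_n(f^{-n}y),$$
where $J_n$ is the Jacobian of $f^n$ along the leaves. These measures are permuted by $f$. A set of full volume has full $\nu$-measure in the leaf of almost every point. If $f$ is $C^\infty$, the local leaves are $C^\infty$ limits of graph transforms, and they depend continuously on the point and on $f$ in the $C^\infty$ topology.
\item[(F3)] (Franks--Manning.) There is a bi-H\"older homeomorphism $h$ homotopic to the identity with $h\circ f=L\circ h$. In $\R^d$, each stable leaf meets each unstable leaf exactly once.
\item[(F4)] (Hirsch--Pugh \cite{HP}.) If $d=3$, the bundles $E^u_f$ and $E^s_f$ are $C^1$.
\end{itemize}

We call an unstable leaf \emph{typical} if the theorems of Oseledets and Birkhoff hold at $\nu$-almost all of its points, for the cocycles and sets under consideration. The leaf of almost every point is typical.

The next result is needed only for Theorem \ref{teo2}.

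\begin{teo}[Ledrappier \cite{Le}; see also \cite{AV}]\label{IP}
Let $T$ be an ergodic automorphism of a Lebesgue probability space $X$. Let $\mathcal B$ be a $\sigma$-algebra with $T^{-1}\mathcal B\subset\mathcal B$ whose iterates generate. Let $A:X\to\GL(2,\R)$ be $\mathcal B$-measurable, with $\log\|A^{\pm1}\|$ integrable and with two equal Lyapunov exponents. If a probability measure on $X\times\R\mathbb P^1$ is invariant under the projective cocycle and projects to the measure of $X$, then its disintegration $x\mapsto\mu_x$ is $\mathcal B$-measurable mod $0$.
\end{teo}

\section{Local Perturbation}\label{LP}

Fix an $L$-invariant splitting $\R^d=E\oplus E'$ with $k=\dim E\ge2$. The main case is $E=\R^d$. Choose an inner product for which the four intersections of $E,E'$ with $E^u,E^s$ are orthogonal, and $L^{-1}|E^u$ and $L|E^s$ are contractions. Elements of $\SL(E)$ are extended by the identity on $E'$. If a matrix $M$ preserves $E$, then $\wedge^jM$ denotes its action on $\wedge^jE$.

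A \emph{perturbation supported in} an open set $\Omega$ is a composition of time-one maps of $C^\infty$ divergence free vector fields tangent to $E$ with compact support in $\Omega$. It preserves the volume and each plane parallel to $E$, and it is isotopic to the identity.

\begin{defi}
Let $\mathcal U\subset\GL(d,\R)$ be open. A $K$-chain of length $p$ in $\mathcal U$ is a sequence $M_0,\dots,M_p$ such that $M_{i+1}=M_i(I+Z_i)$, where $I+Z_i\in\SL(E)$, $Z_i$ has rank at most one, and
$$M_i(I+tZ_i)\in\mathcal U\quad\text{for all } -K\le t\le1 .$$
\end{defi}

The first lemma is a smooth version of the lamination construction of \cite{MS}.

\begin{lema}\label{laminate}
Given $p$ and $\eps>0$ there is $K$ with the following property. For every $K$-chain $M_0,\dots,M_p$ in $\mathcal U$ and every bounded open set $\Omega$, there is a perturbation $g$ supported in $\Omega$ such that $M_0Dg\in\mathcal U$ everywhere, and $M_0Dg=M_p$ on an open subset of $\Omega$ of relative measure at least $1-\eps$.
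\end{lema}

\begin{proof}
Suppose first that $p=1$ and $Z_0=a\otimes b\ne0$. Then $a\in E$, $b(a)=0$, and there is $a'\in E$ with $b(a')=1$. If $K$ is large in terms of $\eps$, there is a smooth $1$-periodic function $\phi$ with $-K\le\phi''\le1$ and $\phi''=1$ on an interval of length $1-\eps/2$. Let $0\le\vartheta\le1$ be smooth, compactly supported in $\Omega$, and equal to $1$ on an open set $\Omega'$ of relative measure at least $1-\eps/4$. Put
$$H_n=n^{-2}\,\vartheta\,\phi(nb),\qquad X_n=(\partial_{a'}H_n)\,a-(\partial_aH_n)\,a'.$$
The field $X_n$ is divergence free and tangent to $E$, and
$$X_n=O(n^{-1}),\qquad b(X_n)=O(n^{-2}),\qquad DX_n=\vartheta\phi''(nb)Z_0+O(n^{-1}).$$
So $\vartheta$ and $nb$ vary by $O(1/n)$ along an orbit in unit time. Since $Z_0^2=0$, the time-one map satisfies $Dg=I+\vartheta\phi''(nb)Z_0+O(1/n)$. Hence $M_0Dg\in\mathcal U$ for large $n$. At points of $\Omega'$ outside an $O(1/n)$-neighborhood of its boundary, we have exactly $g(x)=x+n^{-1}\phi'(nb(x))a$. Thus $Dg=I+Z_0$ on an open set of relative measure at least $1-\eps$, for large $n$.

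For general $p$ we apply this $p$ times, with $\eps/p$ in place of $\eps$. If $M_0Dg=M_i$ on an open set $\Omega_i$, take $g'$ supported in $\Omega_i$ for the chain $M_i,M_{i+1}$, and replace $g$ by $g\circ g'$.
\end{proof}

We now find chains from $L^N$ to matrices with prescribed singular values, without losing hyperbolicity on the way. Say that $M$ is \emph{$\kappa$-hyperbolic} if
\begin{equation}\label{hyp}
\max(|v^u|,|w^s|)<\kappa\max(|w^u|,|v^s|)\qquad\text{whenever } w=Mv,\ v\neq0 .
\end{equation}
This is an open condition. Let $\eta^0\in\R^k$ be the spectrum of $L|E$ and $k_u=\dim(E\cap E^u)$. Let $\mathcal P$ be the set of $\eta\in\R^k$ such that
\begin{itemize}
\item $\eta_1>\dots>\eta_k$, with $k_u$ positive and $k-k_u$ negative entries;
\item $\sum_i\eta_i=\sum_i\eta^0_i$;
\item if $0<k_u<k$, then $\sum_{i\le k_u}\eta_i<\sum_{i\le k_u}\eta^0_i$.
\end{itemize}
It is an open subset of an affine hyperplane.

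\begin{lema}\label{chain}
Let $\eta\in\mathcal P$. There are $c,C>0$ such that, for every $K$ and all large $N$, there is a $K$-chain of length $4k$ in
$$\mathcal U_N=\{M:\ M\text{ is $e^{-cN}$-hyperbolic and }\|M^{\pm1}\|<e^{CN}\}$$
from $L^N$ to a matrix whose restriction to $E$ has singular values $e^{N\eta_1},\dots,e^{N\eta_k}$.
\end{lema}

\begin{proof}
Take $c>0$ such that all $|\lambda_i(L)|$ and $|\eta_i|$ exceed $2c$, and put $\mu=e^{2cN}$. The set $\mathcal U_N$ is invariant under left and right multiplication by isometries preserving our four orthogonal subspaces. By the singular value decomposition we may therefore replace $L^N$ by a positive diagonal matrix. For large $N$ its unstable entries are at least $\mu$ and its stable entries are at most $1/\mu$.

We bring the entries corresponding to $E$ to their targets by \emph{transfers}. A transfer takes an entry $a$ above its target and an entry $b$ below its target, and moves both toward their targets, with constant product, until one of them arrives. First make all possible transfers between two unstable entries or between two stable entries. By the definition of $\mathcal P$, no unstable entry is then below its target and no stable entry is above its target. So in the remaining transfers $a$ is unstable and $b$ is stable. There are at most $k$ transfers, and each entry stays between its initial and final values.

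Consider a transfer $(a,b)\mapsto(a',b')$, with $a'<a$. Put $q=\sqrt{ab}$ and $\gamma=(a'-a)b/q\in(-q,0)$. In the corresponding $2\times2$ block we use the chain
$$\begin{pmatrix}a&0\\0&b\end{pmatrix},\quad
\begin{pmatrix}a&q\\0&b\end{pmatrix},\quad
\begin{pmatrix}a'&q\\\gamma&b\end{pmatrix},\quad
\begin{pmatrix}a'&0\\\gamma&b'\end{pmatrix},\quad
\begin{pmatrix}a'&0\\0&b'\end{pmatrix}.$$
All determinants equal $q^2$, and consecutive differences have rank one. Let $Y$ lie on one of the four segments, extended to $-K\le t\le1$. Then $\det Y=q^2$ and
$$|Y_{12}|,|Y_{21}|\le(K+1)q,\qquad |Y_{11}|,|Y_{22}|\le(K+1)\max(a,b'),\qquad Y_{11}\ge a'.$$
There are three cases.
\begin{itemize}
\item Both entries are stable. Then $\|Y\|\le2(K+1)/\mu$.
\item Both are unstable. Then $a,b',q\le q^2/\mu$, so $\|Y^{-1}\|=\|Y\|/q^2\le2(K+1)/\mu$.
\item The first is unstable and the second is stable. The relation $w=Yv$ reads
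$$v_1=(w_1-Y_{12}v_2)/Y_{11},\qquad w_2=(Y_{21}w_1+q^2v_2)/Y_{11}.$$
The four coefficients are at most $(K+1)/\mu$ in modulus, because $q/a'=\sqrt{b'/a'}$ and $q^2/a'=b'$.
\end{itemize}
In each case the full matrix is $O(K+1)\mu^{-1}$-hyperbolic. Its norm and the norm of its inverse are at most $2(K+1)e^{C'N}$, where $C'$ depends only on $L$ and $\eta$. Take $C=C'+1$ and $N$ large.
\end{proof}

The last perturbation serves to prevent cancellations. Let $\mathcal V$ be the set of matrices $P$ such that $P^{\pm1}-I$ have operator norm less than $1/10$ for the norm $\max(|v^u|,|v^s|)$.

\begin{lema}\label{mixer}
For each $\eps>0$ there are a perturbation $R$ supported in $(0,1)^d$ with $DR\in\mathcal V$, and disjoint open sets $U_1,\dots,U_p\subset(0,1)^d$, each of measure at least $(1-\eps)/p$, such that:
\begin{itemize}
\item $DR$ equals a constant $P_i\in\SL(E)$ on $U_i$;
\item for $1\le j<k$ and nonzero $w\in\wedge^jE$, $\ell\in(\wedge^jE)^*$, we have $\ell(\wedge^jP_i\,w)\ne0$ for at least $(1-\eps)p$ indices $i$.
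\end{itemize}
\end{lema}

\begin{proof}
The Lie algebra of $\SL(E)$ has a basis of rank one nilpotent matrices $Z_i$, and $(t_i)\mapsto\prod_i(I+t_iZ_i)$ is a local diffeomorphism at $0$. Let $K$ be given by Lemma \ref{laminate} for $\eps$ and the length $k^2-1$. Every element of some neighborhood $\mathcal O$ of $I$ in $\SL(E)$ is then the end of a $K$-chain of that length in $\mathcal V$, starting at $I$.

Since $\wedge^jE$ is an irreducible representation, the functions $P\mapsto\ell(\wedge^jP\,w)$ are nonzero. They lie in a space of analytic functions on the connected group $\SL(E)$, of some finite dimension $n_0$. The determinant obtained by evaluating a basis of this space at $n_0$ points is a nonzero analytic function of the points. So for generic $P_1,\dots,P_p\in\mathcal O$, no nonzero function of the space vanishes at $n_0$ of them. Take $p\ge n_0/\eps$, cut the cube into $p$ equal slabs, and apply Lemma \ref{laminate} in each slab.
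\end{proof}

\section{Family of Anosov Diffeomorphisms}\label{family}

Fix $\xi\in\mathcal P$. For small $\beta_0>0$ the point $(\xi-\beta_0\eta^0)/(1-\beta_0)$ lies in $\mathcal P$, hence in the interior of a simplex with vertices $\eta^1,\dots,\eta^k\in\mathcal P$. So every $\zeta$ in a small closed ball $\mathfrak B\subset\mathcal P$ centered at $\xi$ can be written as
$$\zeta=\sum_{i=0}^k\beta_i(\zeta)\eta^i,\qquad \sum_{i=0}^k\beta_i(\zeta)=1,$$
where the $\beta_i$ are positive affine functions and $\beta_0$ is constant. For $i\ge1$ put $\bar\beta_i=\beta_i(\xi)+\beta_0/k$. These numbers add up to $1$, and we take $\mathfrak B$ so small that $\beta_i(\zeta)<\bar\beta_i$. Take $c,C$ valid in Lemma \ref{chain} for $\eta^1,\dots,\eta^k$.

The remaining parameters are chosen in this order: a small $\eps>0$, the map $R$ of Lemma \ref{mixer}, an integer $r\ge2$, a large integer $N$, and a small $\delta$ with $1/\delta\in\mathbb N$. We put
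$$\kappa=2e^{-cN}.$$

For $1\le i\le k$, Lemmas \ref{laminate} and \ref{chain} give a perturbation $g_i$ supported in the unit ball such that $L^NDg_i\in\mathcal U_N$ everywhere and $L^NDg_i=M_i$ on an open set of relative measure at least $1-\eps$. The singular values of $M_i|E$ are $e^{N\eta^i_1},\dots,e^{N\eta^i_k}$. Put $M_0=L^N$.

By Rokhlin's lemma and regularity of $m$, there is an open set of measure greater than $(1-\eps)/N$ whose first $N$ iterates under $L$ are disjoint. Filling it with small balls, we obtain a finite union $B$ of disjoint closed balls such that $B,LB,\dots,L^{N-1}B$ are disjoint. After shrinking the balls, we may divide them into $k$ groups, the $i$-th of total measure $(1-\eps)\bar\beta_i/N$.

In each ball of the $i$-th group, take the concentric ball of relative volume $\beta_i(\zeta)/\bar\beta_i$ and place in it a homothetic copy of $g_i$. This defines a perturbation $g_\zeta$ of $\T^d$, continuous in $\zeta$ for the $C^\infty$ topology. The shells left untouched have total measure $(1-\eps)\beta_0/N$. Hence there are compact sets $\Omega_i=\Omega_i(\zeta)$, $0\le i\le k$, and $\tau>0$ independent of $\zeta$, such that:
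\begin{itemize}
\item $N\,m(\Omega_i)\ge(1-3\eps)\beta_i(\zeta)$;
\item the $\tau$-neighborhoods of the $\Omega_i$ are disjoint subsets of $B$, and $L^NDg_\zeta=M_i$ on that of $\Omega_i$;
\item the support of $g_\zeta$ is at distance more than $\tau$ from $\T^d\setminus B$.
\end{itemize}
Since $Nm(B)\le1$, we get
\begin{equation}\label{weights}
\sum_{i=0}^k|N\,m(\Omega_i)-\beta_i(\zeta)|\le6\eps .
\end{equation}

Let $R_\delta$ be the homothetic copy of $R$ on each cube of the grid $\delta\Z^d$ at distance more than $\tau/2$ from $\T^d\setminus B$, and the identity elsewhere. Our family is
$$f_\zeta=L\circ g_\zeta\circ R_\delta,\qquad \zeta\in\mathfrak B .$$
We often write $f=f_\zeta$. An orbit consists of \emph{passages}, which are runs of $N$ steps starting in $B$, and of \emph{free steps}, at which $f=L$. Near $B$ we have $f^N=L^N\circ g_\zeta\circ R_\delta$. Regarding $DR$ as a function on $\T^d$, we have for small $\delta$
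\begin{equation}\label{block}
Df^N(x)=M_i\,DR(x/\delta)\qquad\text{if } d(x,\Omega_i)<\tau/4 .
\end{equation}

The derivative of $f$ preserves $E$, acts as $L$ on $\R^d/E$, and has the same determinant as $L$ on $E$. For $1\le j<k$ we consider the cocycle $A=\wedge^jDf$ on $\wedge^jE$. Let $\D$ be the closed unit ball of $E^u$. The following lemma is proved in the Appendix.

\begin{lema}\label{geometry}
There are $C_1$, depending only on $L$ and $C$, and $C_r$, depending also on $r$ and $R$, such that the following holds for large $N$, small $\delta$ and all $\zeta\in\mathfrak B$.
\begin{itemize}
\item[(a)] The map $f$ is Anosov. Its lifted unstable leaves are graphs over $E^u$, which we parametrize by $\iota_x(t)=x+t+\varphi_x(t)$, with $\varphi_x:E^u\to E^s$ and $\varphi_x(0)=0$. We have $\|(A^N)^{\pm1}\|\le e^{C_1N}$ on a passage and $\|A^{\pm1}\|\le e^{C_1}$ on a free step.
\item[(b)] Let $x$ and $x'=f^nx$ be consecutive visits to $B$. Define $\psi$ on $\D$ by $f^{-n}\iota_{x'}(\delta t/\kappa)=\iota_x(\delta\psi(t))$. Then $\psi(\D)\subset\D$, $\|\psi\|_{C^r}\le C_r$, and $t\mapsto A^n(\iota_x(\delta\psi(t)))$ has $C^r$ norm at most $C_re^{C_1n}$.
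\item[(c)] For such $x'$ and $|t|\le\delta\kappa^{-1/4}$ we have $\|D\varphi_{x'}(t)\|\le\kappa$. On this ball the density of $\nu$ in the coordinate $t$ varies by a factor at most $2$.
\end{itemize}
\end{lema}

Balls and Lebesgue measure in unstable leaves will always refer to the coordinate $t$. We write $W(x,\sigma)=\iota_x(\sigma\D)$.

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}

\subsection{Vector fields along unstable leaves}

In this subsection $r\ge2$ and $0<\kappa<1$ are arbitrary. A nonzero $C^r$ map $V:\D\to\wedge^jE$ is \emph{tame} if
$$\sup_{\D}|D^rV|\le\kappa^{-r/2}\sup_{\kappa\D}|V| .$$
In this case the map $V^\flat(t)=V(\kappa^{3/4}t)/\sup_{\kappa^{3/4}\D}|V|$ belongs to
$$\mathcal K(r,\kappa)=\text{the $C^0$ closure of }\big\{V:\ \sup_\D|V|=1,\ \sup_\D|D^rV|\le\kappa^{r/4}\big\}.$$
The norm $[V]=\sup|V|+\sup|D^rV|$ is equivalent to the $C^r$ norm on $\D$. So $\mathcal K(r,\kappa)$ is $C^0$ compact and consists of $C^{r-1}$ maps. By Taylor's formula:
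\begin{itemize}
\item[($*$)] if $\kappa_n\to0$ and $V_n\in\mathcal K(r,\kappa_n)$, then a subsequence of $V_n$ converges uniformly to a nonzero polynomial.
\end{itemize}

\begin{lema}\label{tame}
Let $V_{i+1}(t)=A_i(t)V_i(\kappa\psi_i(t))$ for $i\ge0$, where $\psi_i:\D\to\D$ fixes $0$ and $V_0(0)\ne0$. Suppose that
$$\|\psi_i\|_{C^r}\le C_0,\qquad\|A_i\|_{C^r}\le C_0e^{a_i},\qquad\|A_i(0)^{-1}\|\le e^{a_i}.$$
Then the number $b$ of indices $i<n$ for which $V_i$ is not tame satisfies
$$b\cdot\frac r2\log\frac1\kappa\le2\sum_{i<n}a_i+C'n+\log\frac{[V_0]}{|V_0(0)|},$$
where $C'$ depends only on $r$, $C_0$ and the dimensions.
\end{lema}

\begin{proof}
The chain rule and Leibniz's rule give $[V_{i+1}]\le\frac12e^{C'+a_i}[V_i(\kappa\,\cdot)]$. We have
$$[V(\kappa\,\cdot)]\le\sup_{\kappa\D}|V|+\kappa^r\sup_\D|D^rV| .$$
This is always at most $[V]$, and it is at most $2\kappa^{r/2}[V]$ if $V$ is not tame. Therefore
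$$e^{-\sum a_i}|V_0(0)|\le|V_n(0)|\le[V_n]\le e^{C'n+\sum a_i}\kappa^{rb/2}[V_0].\qedhere$$
\end{proof}

\begin{lema}\label{cover}
Let $Y$ be a Borel subset of an unstable leaf. Suppose that for each $x\in Y$ the density of $\nu$ varies by a factor at most $2$ on $W(x,\sigma)$, and $Y$ has relative Lebesgue measure at most $\alpha$ in $W(x,\sigma)$. Then
$$\nu(Y)\le2^{u+1}\alpha\;\nu\Big(\bigcup_{x\in Y}W(x,\sigma)\Big).$$
\end{lema}

\begin{proof}
Take a maximal family of points $x_i\in Y$ at mutual distances greater than $\sigma$. The balls $W(x_i,\sigma)$ cover $Y$, the balls $W(x_i,\sigma/2)$ are disjoint, and $\nu(Y\cap W(x_i,\sigma))\le2^{u+1}\alpha\,\nu(W(x_i,\sigma/2))$.
\end{proof}

\begin{lema}\label{equi}
Given $\eps$, $R$ and $r$, there are $\theta,\kappa_0\in(0,1)$ with the following property. Let $\kappa<\kappa_0$, $V\in\mathcal K(r,\kappa)$, and let $\ell$ be a unit covector. Let $z:\D\to\T^d$ be continuous, with $d(z(t),z(0)+\kappa^{-1/4}t)\le\kappa^{3/4}$. Then
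$$|\ell(\wedge^jDR(z(t))\,V(t))|\ge\theta$$
outside a subset of $\D$ of relative measure at most $2\eps$.
\end{lema}

\begin{proof}
Otherwise there are counterexamples $V_n,\ell_n,z_n$ with $\theta_n,\kappa_n\to0$. By ($*$) we may assume that $V_n$ tends to a nonzero polynomial $V$, and that $\ell_n\to\ell$. No nonzero integer covector vanishes on $E^u$. So by the Riemann--Lebesgue lemma, the distribution of $(t,z_n(t))$ tends to the normalized Lebesgue measure of $\D\times\T^d$.

By Lemma \ref{mixer}, at least $(1-\eps)p$ of the polynomials $\ell(\wedge^jP_i\,V(t))$ are nonzero, and these vanish on null sets. Since $(1-\eps)^2>1-2\eps$, the open set
$$\bigcup_i\ \{t:|\ell(\wedge^jP_i\,V(t))|>2\theta'\}\times U_i$$
has measure greater than $1-2\eps$ for some $\theta'>0$. For large $n$ it contains $(t,z_n(t))$ for a proportion greater than $1-2\eps$ of the points $t$. At these points $|\ell_n(\wedge^jDR(z_n(t))V_n(t))|\ge\theta'>\theta_n$, a contradiction.
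\end{proof}

\subsection{Estimate of the exponents}

Let $\Lambda_j(\zeta)$ be the top exponent of $A=\wedge^jDf_\zeta$, that is, the sum of the $j$ largest exponents of $Df_\zeta|E$. Put $S_j(\zeta)=\zeta_1+\dots+\zeta_j$.

\begin{prop}\label{estimate}
There is $C_2$, independent of $\eps$, such that for a suitable choice of $r,N,\delta$, all $\zeta\in\mathfrak B$ and all $1\le j<k$:
\begin{itemize}
\item[(a)] $|\Lambda_j(\zeta)-S_j(\zeta)|\le C_2\eps$;
\item[(b)] if $v$ is a $C^r$ map from an open subset of a typical unstable leaf to $\wedge^jE\setminus\{0\}$, then $\chi(y,v(y))\ge S_j(\zeta)-C_2\eps$ for $\nu$-almost every $y$.
\end{itemize}
\end{prop}

\begin{proof}
Take $r\ge12C_1/(c\eps)$. Let $\theta,\kappa_0$ be given by Lemma \ref{equi}, and $C'$ by Lemma \ref{tame} with $C_0=C_r$. Take $N$ so large that
$$\kappa<\min(\kappa_0,e^{-cN/2}),\quad C'\le C_1N,\quad|\log\theta|\le\eps N,\quad\big|\log\|\wedge^jM_i\|-NS_j(\eta^i)\big|\le\eps N$$
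for all $i,j$. Then take $\delta$ small. The constants in $O(\eps)$ below depend only on $L$ and the $\eta^i$.

Let $Q\subset Q^+$ be concentric closed balls in the domain of $v$, with $Q^+$ slightly larger, so that $\nu(Q^+)\le2\nu(Q)$. Define $v_n(f^ny)=A^n(y)v(y)$. We consider only times $n$ so large that $W(f^ny,\delta/\kappa)\subset f^n(Q^+)$ for all $y\in Q$.

Say that a visit $x=f^ny\in B$ is \emph{tame} if $t\mapsto v_n(\iota_x(\delta t/\kappa))$ is tame. By Lemma \ref{geometry}(a,b), Lemma \ref{tame} applies to the successive visits of an orbit, with $a_i$ equal to $C_1$ times the return time. There are at most $T/N+1$ visits before time $T$. So the number of visits before time $T$ that are not tame is at most
\begin{equation}\label{nottame}
\frac{12C_1T}{rcN}+o(T)\le\frac{\eps T}N+o(T).
\end{equation}

Say that a visit $x=f^ny\in\Omega_i$ is a \emph{loss} if
$$|A^N(x)v_n(x)|<\theta\,\|\wedge^jM_i\|\,|v_n(x)| .$$
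Let $Y_n\subset f^n(Q)$ be the set of tame losses at time $n$ which are preceded by some earlier visit to $B$. Put $\sigma=\delta\kappa^{-1/4}$ and take $x\in Y_n\cap\Omega_i$. The map $v_n(\iota_x(\sigma t))$ is a constant multiple of some $V\in\mathcal K(r,\kappa)$. Let $\ell$ be a unit covector with $|\wedge^jM_i\,w|\ge\|\wedge^jM_i\|\,|\ell(w)|$ for all $w$, and put $z(t)=\iota_x(\sigma t)/\delta$ mod $\Z^d$. By \eqref{block} and $|V|\le1$, a loss at $\iota_x(\sigma t)$ implies
$$|\ell(\wedge^jDR(z(t))V(t))|<\theta.$$
By Lemma \ref{geometry}(c), $z$ satisfies the hypothesis of Lemma \ref{equi}. Hence $Y_n$ has relative measure at most $2\eps$ in $W(x,\sigma)$. These balls lie in $B\cap f^n(Q^+)$, so Lemma \ref{cover} gives
$$\nu(f^{-n}Y_n)\le2^{u+2}\eps\,\nu(Q^+\cap f^{-n}B).$$
Sum over $n<T$ and use \eqref{nottame}. The number of losses before time $T$, averaged over $y\in Q$, is at most $O(\eps)T/N+o(T)$.

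A passage starting in $\Omega_i$ which is not a loss adds at least $N(S_j(\eta^i)-2\eps)$ to $\log|v_n|$. Any other passage adds at least $-C_1N$, and a free step at least $-C_1$. For $\nu$-almost every $y$, visits to $\Omega_i$ have frequency $m(\Omega_i)$, the other visits to $B$ have frequency at most $3\eps/N$, and free steps have frequency $\eps$. Using \eqref{weights}, we obtain
$$\frac1{\nu(Q)}\int_Q\chi(y,v(y))\,d\nu\ge\sum_iN\,m(\Omega_i)S_j(\eta^i)-O(\eps)\ge S_j(\zeta)-O(\eps).$$
As $Q$ is arbitrary, (b) follows from the Lebesgue differentiation theorem. This also gives the lower bound in (a).

For the upper bound, \eqref{block} gives $\log\|A^N\|\le N(S_j(\eta^i)+2\eps)$ on $\Omega_i$ if $N$ is large. The same frequencies and submultiplicativity give $\Lambda_j(\zeta)\le S_j(\zeta)+O(\eps)$.
\end{proof}

Let $\lambda^E(\zeta)\in\R^k$ be the spectrum of $Df_\zeta|E$. It has the same sum as $\zeta$, and each coordinate is within $2C_2\eps$ of that of $\zeta$. We now fix $\eps$ so small that, for all $\zeta\in\mathfrak B$,
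\begin{equation}\label{close}
|\lambda^E(\zeta)-\zeta|<\text{radius of }\mathfrak B,\qquad 6C_2\eps<\min_j(\zeta_j-\zeta_{j+1}).
\end{equation}
We also fix $R,r,N,\delta$. By \eqref{close}, the second exponent of $A$ is smaller than $S_j(\zeta)-C_2\eps$. So the top exponent is simple, and in the notation of (F1), Proposition \ref{estimate}(b) gives:
\begin{itemize}
\item[($**$)] for every $C^r$ map $v$ on a ball of a typical leaf, $\ell_y(v(y))\ne0$ at almost every point where $v(y)\neq0$.
\end{itemize}

\subsection{Continuity of the exponents}

\begin{prop}\label{continuity}
Each $\Lambda_j$ is continuous on $\mathfrak B$.
\end{prop}

\begin{proof}
Upper semicontinuity follows from $\Lambda_j=\inf_n\frac1n\int\log\|A^n\|\,dm$. We prove lower semicontinuity.

Define $\psi_n$ by $f^{-n}\circ\iota_{f^nx}=\iota_x\circ\psi_n$. There are $c_3,C_3>0$ such that $\|A^{\pm1}\|\le e^{C_3}$ and, for every $l\ge1$ and uniformly in $x$ and $\zeta$,
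\begin{equation}\label{uniform}
|D^l\psi_n|\le C(l)e^{-c_3n},\qquad\|A^n\circ\iota_x\circ\psi_n\|_{C^l}\le C(l)e^{C_3n}.
\end{equation}
Here $c_3$ and $C_3$ do not depend on $l$. Indeed, for $l=1$ the first bound is uniform hyperbolicity. For $l>1$, the chain rule and induction bound $|D^l\psi_n|$ by a constant times $\sum_{i\le n}e^{-c_3(n-i)}e^{-2c_3i}$. The second bound follows from Leibniz's rule, which produces at most $n^l$ terms, each with at most $l$ differentiated factors.

Fix $\zeta$, write $\Lambda=\Lambda_j(\zeta)$, and let $\alpha>0$. Take an integer $r'>r$ with $r'\ge12C_3/(c_3\alpha)$, and then a large integer $N'$. Put
$$\kappa'=e^{-c_3N'/2},\qquad\sigma=(\kappa')^{3/4},\qquad\mathcal K=\mathcal K(r',\kappa').$$
From now on tameness refers to $r'$ and $\kappa'$. If $N'$ is large, the following hold for the whole family.
\begin{itemize}
\item[(i)] The density of $\nu$ varies by a factor at most $2$ on each $W(x,\sigma)$.
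\item[(ii)] Each $V\in\mathcal K$ vanishes on a set of relative measure at most $\alpha$.
\item[(iii)] Let $v\neq0$ be a constant vector and $v_n(f^ny)=A^n(y)v$. For every $y$, the times $n$ at which $v_n\circ\iota_{f^ny}|\D$ is not tame have upper density at most $\alpha$.
\end{itemize}
Item (ii) follows from ($*$). Item (iii) follows from \eqref{uniform} and Lemma \ref{tame}, applied along each residue class modulo $N'$, with the maps $\psi_{N'}/\kappa'$ and $a_i=C_3N'$.

For the map $f_\zeta$, let $X_q$ be the closed set of points $x$ such that, for every $V\in\mathcal K$,
$$|A^q(\iota_x(\sigma t))V(t)|\ge2e^{q(\Lambda-\alpha)}$$
outside a set of $t\in\D$ of relative measure at most $3\alpha$. We claim that a point $x$ with typical leaf lies in $X_q$ for all large $q$. The elements of $\mathcal K$ are $C^r$. So by ($**$) and (ii), each function $t\mapsto\ell_{\iota_x(\sigma t)}(V(t))$ vanishes on a set of relative measure at most $\alpha$. By compactness of $\mathcal K$, there is $\theta_x>0$ such that each of these functions has modulus at least $\theta_x$ outside a set of relative measure $2\alpha$. The claim now follows from (F1) and Egorov's theorem. Fix $q$ with $m(X_q)>1-\alpha$.

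Now pass to $f=f_{\zeta'}$ with $\zeta'$ close to $\zeta$, keeping the set $X_q$. By (F2), the matrices $A^q(\iota_x(\sigma t))$ change by less than $e^{q(\Lambda-\alpha)}$, uniformly in $x$ and $t$. Take a ball $Q$ in a typical leaf of $f$, and $v_n$ as in (iii). Let $Y_n$ be the set of $x\in f^n(Q)\cap X_q$ such that $v_n\circ\iota_x$ is tame and
\begin{equation}\label{loss2}
|A^q(x)v_n(x)|<e^{q(\Lambda-\alpha)}|v_n(x)| .
\end{equation}
For $x\in Y_n$, apply the definition of $X_q$ to $(v_n\circ\iota_x)^\flat$. It shows that $Y_n$ has relative measure at most $3\alpha$ in $W(x,\sigma)$. By Lemma \ref{cover}, $\nu(f^{-n}Y_n)\le O(\alpha)\nu(Q)$ for large $n$.

Together with (iii) and ergodicity, this shows that the times at which \eqref{loss2} holds have frequency $O(\alpha)$, on average over $Q$. Since
$$\chi(y,v)=\lim_{T\to\infty}\frac1T\sum_{n<T}\frac1q\log\frac{|A^{n+q}(y)v|}{|A^n(y)v|},$$
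we conclude that $\Lambda_j(\zeta')\ge\Lambda-O(\alpha)$. The implied constant depends only on $u$ and $C_3$, and $\alpha$ is arbitrary.
\end{proof}

\subsection{Realization of the spectra}

By \eqref{close} and Proposition \ref{continuity}, the map $\zeta\mapsto\xi+\zeta-\lambda^E(\zeta)$ is continuous and sends $\mathfrak B$ into itself. Brouwer's theorem gives $\zeta$ with $\lambda^E(\zeta)=\xi$. Since $Df_\zeta$ acts as $L$ on $\R^d/E$, we have proved the following.

\begin{prop}\label{realize}
For every $\xi\in\mathcal P$ there is a $C^\infty$ volume preserving Anosov diffeomorphism isotopic to $L$ whose spectrum consists of the entries of $\xi$ and the exponents of $L|E'$.
\end{prop}

Taking $E=\R^d$ gives the first assertion of Theorem \ref{teo1}. For the case of equality with $u=d-1$, take $E=E^u$ if $d\ge3$, and $f=L$ if $d=2$. The case $u=1$ follows by inversion. This proves Theorem \ref{teo1}. $\blacksquare$

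Theorem \ref{teo1} also gives the simple spectra in Theorem \ref{teo2}. Suppose that $\xi_1=\xi_2=\lambda_2(L)$. If $\lambda_1(L)=\lambda_2(L)$, take $f=L$. Otherwise let $E$ be the sum of the strong unstable and the stable eigenlines of $L$. Then $(\lambda_2(L),-2\lambda_2(L))\in\mathcal P$, and Proposition \ref{realize} applies.

\subsection{Double exponents on $\T^3$}

It remains to prove that the condition in Theorem \ref{teo2} is necessary. Let $f$ be a $C^2$ volume preserving Anosov diffeomorphism of $\T^3$ homotopic to $L$, with $\lambda_1(f)=\lambda_2(f)=\lambda>0$. It suffices to show that
\begin{equation}\label{goal}
e^\lambda\text{ is the modulus of an eigenvalue of }L,
\end{equation}
because \eqref{entropy} then forces $\lambda=\lambda_2(L)$. In this subsection $A=Df|E^u_f$. We lift $f$ and $h$ to $\R^3$ so that $h\circ f=L\circ h$.

{\bf Holonomies.} For $y\in W^s(x)$, let $H^s_{x,y}:E^u_f(x)\to E^u_f(y)$ be the derivative of the stable holonomy, which exists by (F4). These maps compose along leaves and commute with $A$.

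They are also locally H\"older in $(x,y)$. Indeed, by (F4), $H^s_{x,y}$ differs by $O(d(x,y))$ on local leaves from the orthogonal projection $\Pi_{x,y}$ between the two planes. By bounded distortion along the one-dimensional stable leaves,
$$\|H^s_{x,y}-A^n(y)^{-1}\Pi_{f^nx,f^ny}A^n(x)\|\le \text{const}\cdot\|A^n(y)^{-1}\|\,\|A^n(x)\|\,\|Df^n|E^s_f(x)\| .$$
The product of the last two factors is bounded, since $f$ preserves volume. So $H^s$ is approximated exponentially fast by maps whose Lipschitz constants grow at most exponentially. This implies H\"older continuity.

Unstable holonomies exist on almost every leaf, as in \cite{Vi}. Since the two exponents are equal, $\frac1q\int\log(\|A^q\|\|(A^q)^{-1}\|)\,dm\to0$. By Birkhoff's theorem for $f^{-q}$ and uniform continuity, for almost every $x$ the product $\|A^n(f^{-n}y)\|\,\|A^n(f^{-n}y)^{-1}\|$ grows subexponentially, locally uniformly in $y\in W^u(x)$. Along the backward orbit of $x$, use $C^1$ trivializations of $E^u_f$ from a finite family. For $y$ in the local leaf put $H_n(y)=A^n(f^{-n}y)A^n(f^{-n}x)^{-1}$. Differentiating along the leaf gives $DH_n=\omega_nH_n$, where
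$$\omega_n(y)=\sum_{i=1}^nA^{i-1}(f^{-i+1}y)\,D(A\circ f^{-i})(y)\,A^i(f^{-i}y)^{-1}.$$
The terms decay exponentially and $H_n(x)=I$. So $H_n$ converges in $C^1$ to an invertible limit $H^u_{x,y}$. A change of trivializations inserts an exponentially small error between the two factors of $H_n$, and does not affect the limit. Hence the maps $H^u$ compose, commute with $A$, and extend to whole leaves.

\begin{lema}\label{invariant}
There is a continuous $A$-invariant family of probability measures $\mu_x$ on $\mathbb PE^u_f(x)$, $x\in\T^3$, which is invariant under $H^s$, and under $H^u$ along some unstable leaf $W$.
\end{lema}

\begin{proof}
Take an invariant measure of the projective cocycle which projects to $m$, and let $\mu_x$ be its disintegration. Fix a Markov partition. Use $H^s$ to identify the fibers over each stable plaque with the fiber over one of its points. The cocycle becomes constant on plaques and remains bounded. By Theorem \ref{IP}, $\mu$ is $H^s$-invariant on plaques, outside a null set.

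For the unstable side, let $X$ be the union of the unstable plaques on which $H^u$ exists and is bounded by a given constant. The first return map of $f^{-1}$ to $X$ sends plaques into plaques, and its return time is constant on plaques. After identifying fibers by $H^u$, the induced cocycle is constant on plaques. It is log-integrable by Kac's formula and has equal exponents. So Theorem \ref{IP} applies again. Letting the constant tend to infinity, we get $H^u$-invariance on plaques, outside a null set.

By iteration, there is a set of full measure on which $\mu$ is invariant under both holonomies along whole leaves. Choose a lifted unstable leaf $W$ on which $H^u$ exists and almost every point lies in this set. Transport the measure at one such point to all of $W$ by $H^u$, and then to $\R^3$ by $H^s$, using (F3). The resulting family is continuous. It agrees with $\mu$ almost everywhere, because the stable projection $\pi:\R^3\to W$ is a $C^1$ submersion. Hence it is $\Z^3$-periodic and $A$-invariant everywhere.
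\end{proof}

The map $f$ and the group $\Z^3$ act on the plane $W$ by the $C^1$ diffeomorphisms
$$\bar f(y)=\pi(fy),\qquad T_\gamma(y)=\pi(y+\gamma),\qquad\text{with}\quad\bar f\,T_\gamma\bar f^{-1}=T_{L\gamma}.$$
They preserve the family $\mu$. The homeomorphism $y\mapsto h(y)^u$ conjugates them to $L|E^u$ and to the translations by $\gamma^u$. These translations form a dense subgroup of $E^u$, and $\gamma^u\ne0$ for $\gamma\ne0$.

To prove \eqref{goal} we may replace $f$ by a power and $\Z^3$ by an integer multiple. In particular we assume that $\bar f$ preserves orientation. All the $\mu_x$ are projectively equivalent, so there are two cases.

{\bf Case 1: the measures have no atoms.} The conformal barycenter \cite{DE} assigns equivariantly a conformal structure on $\R^2$ to each nonatomic probability measure on $\R\mathbb P^1$. So $W$ has a conformal structure invariant under $\bar f$ and the $T_\gamma$. It is $C^1$, since it is transported by $H^u$. By uniformization, $W$ is the disc or $\mathbb C$. The automorphism $\bar f$ has an expanding fixed point, so $W=\mathbb C$ and $\bar f(z)=az+a'$.

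For $\gamma\neq0$ the automorphism $T_\gamma$ has no fixed point, so it is a translation by some $t(\gamma)\ne0$. The homomorphism $t$ satisfies $t(L\gamma)=a\,t(\gamma)$, so $a$ is an eigenvalue of $L$. The Euclidean metric pulls back under $\pi$ to a continuous periodic metric on $E^u_f$, which $A$ multiplies by $|a|$. Thus $e^\lambda=|a|$.

{\bf Case 2: the measures have atoms.} The atoms of maximal mass define finitely many line fields on $\R^3$. After passing to a power and a finite cover, we have an invariant H\"older line field $F\subset E^u_f$ on the torus. It is $H^s$-invariant and $C^1$ along $W$. So it integrates to a $C^1$ foliation of $W$ by properly embedded lines, invariant under $\bar f$ and the $T_\gamma$.

The image of this foliation in $E^u$ is invariant under a dense group of translations, hence under all translations. Its leaf through $0$ is therefore a closed subgroup homeomorphic to $\R$. So it is an eigenline $F_0$ of $L$, and the other leaves are parallel to it. In particular the leaf space is homeomorphic to $\R$, and local transversals give it a $C^1$ structure.

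Composing with $\pi$, we get a $C^1$ submersion $\Theta:\R^3\to\R$. Its fibers are tangent to $F\oplus E^s_f$, and they are the $h$-preimages of the planes parallel to $F_0\oplus E^s$. The map $f$ and the deck transformations induce $C^1$ diffeomorphisms of $\R$. Write $\Theta\circ f=\hat f\circ\Theta$.

Let $a(x)$ be the logarithm of the expansion of $Df(x)$ on $\R^3/(F\oplus E^s_f)$. It is a H\"older function on the torus, and $\int a\,dm=\lambda$. Put $b(x)=\log\|d\Theta_x\|$ on $\R^3$. Then
\begin{equation}\label{cohom}
a(x)=b(x)-b(fx)+\log|\hat f'(\Theta x)| .
\end{equation}
For $x,y$ in the same fiber, $b(x)-b(y)$ is invariant under deck transformations. So it tends to zero uniformly with $|x-y|$.

We claim that $a$ is cohomologous to a constant. The argument uses the Fourier obstructions to the cohomological equation, as in \cite{Ve}. Let $a_0$ be $a\circ h^{-1}$ minus its Lebesgue mean. For $p\in F_0$ and $q\in E^s$ write
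$$\Box\phi(x)=\phi(x)-\phi(x+p)-\phi(x+q)+\phi(x+p+q).$$
The series $\sum_{n\in\Z}\Box(a_0\circ L^n)$ converges uniformly, since $L^{-n}p$ and $L^nq$ decay exponentially as $n\to+\infty$. By \eqref{cohom}, its partial sum from $-n$ to $n-1$ equals
$$\Box(b\circ h^{-1}\circ L^{-n})-\Box(b\circ h^{-1}\circ L^{n}),$$
which tends to zero. Taking the Fourier coefficient at a frequency $\mathbf n\ne0$ gives
$$(1-e^{2\pi i\mathbf n\cdot p})(1-e^{2\pi i\mathbf n\cdot q})\sum_{n\in\Z}\widehat{a_0\circ L^n}(\mathbf n)=0 .$$
A hyperbolic matrix in $\GL(3,\Z)$ has irreducible characteristic polynomial, so $\mathbf n$ is orthogonal to no eigenline. As $p$ and $q$ are arbitrary, the sum vanishes.

Thus $\sum_n\int(a_0\circ L^n)\phi\,dm=0$ for every trigonometric polynomial $\phi$. Correlations of H\"older functions decay exponentially, and $a_0$ is a limit of trigonometric polynomials in a H\"older norm of smaller exponent. So the identity holds for $\phi=a_0$, which means that $a_0$ has zero asymptotic variance. A H\"older function with zero mean and zero asymptotic variance is a continuous coboundary (\cite[Chapter 4]{PP} and Liv\v sic's theorem). This proves the claim: $a=\lambda+w\circ f-w$ with $w$ continuous on the torus.

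Put $\tilde b=b+w$. By \eqref{cohom},
$$\tilde b(fx)-\tilde b(x)=\log|\hat f'(\Theta x)|-\lambda .$$
So for $x,y$ in the same fiber, $\tilde b(x)-\tilde b(y)$ is invariant under $f$. Iterating forward or backward shows that it vanishes when $h(x)-h(y)$ lies in $E^s$ or in $F_0$. Hence $\tilde b$ is constant on fibers, and after a $C^1$ change of coordinate in the target of $\Theta$ we have $\tilde b=0$.

Now $\|d\Theta\|$ is periodic. So the deck transformations, which preserve the orientation of the leaf space, act on it by translations $t(\gamma)$, not all zero. Also $|\hat f'|=e^\lambda$. Therefore $t(L\gamma)=\pm e^\lambda t(\gamma)$ with a fixed sign. This proves \eqref{goal} and Theorem \ref{teo2}. $\blacksquare$

\section{Appendix: Cone constructions and estimates along unstable leaves}

We prove Lemma \ref{geometry}. Assume $\kappa\le1/4$. The letter $C_r$ denotes constants independent of $N$, $\delta$ and $\zeta$. The constants in $O_N(\cdot)$ may depend on $N$ and on the tower, but not on $\delta$ or $\zeta$. Call a point \emph{regular} if it is not in $LB\cup\dots\cup L^{N-1}B$. Passages and free steps begin and end at regular points.

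\subsection{Invariant cones}

Put
$$\mathcal C^u(s)=\{v:|v^s|\le s|v^u|\},\qquad\mathcal C^s(s)=\{v:|v^u|\le s|v^s|\}.$$
The derivative along a passage is $MP$, with $M\in\mathcal U_N$ and $P\in\mathcal V$. This gives the norm bounds in (a).

The matrix $P$ sends $\mathcal C^u(1)$ into $\mathcal C^u(2)$, and reduces $|v^u|$ by at most a factor $2$. Let $0\ne v\in\mathcal C^u(2)$ and $w=Mv$. The matrix $M$ is $\frac\kappa2$-hyperbolic and $\frac\kappa2|v^s|<|v^u|$. So the maximum on the right of \eqref{hyp} is $|w^u|$, and both $|v^u|$ and $|w^s|$ are at most $\frac\kappa2|w^u|$. Hence $MP$ sends $\mathcal C^u(1)$ into $\mathcal C^u(\kappa)$ and multiplies $|v^u|$ by at least $1/\kappa$.

In the same way $M^{-1}$ sends $\mathcal C^s(1)$ into $\mathcal C^s(\kappa/2)$. So $(MP)^{-1}$ preserves $\mathcal C^s(1)$ and multiplies $|v^s|$ by at least $1/\kappa$. The maps $L$ and $L^{-1}$ also preserve and expand the respective cones.

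The cone criterion gives a uniformly hyperbolic splitting at the regular points. Every point is within $N$ iterates of a regular one, so $f$ is Anosov, with constants independent of $\delta$ and $\zeta$. The unstable spaces have slope $O_N(1)$ over $E^u$. Therefore the projection of a lifted unstable leaf to $E^u$ is a covering, hence a diffeomorphism. This proves (a).

\subsection{Higher derivatives}

Rescale all lengths by $1/\delta$. Call a germ of a graph $\varphi$ over $E^u$ \emph{good} if $|D^l\varphi|\le1$ at its base point, for $1\le l\le r$. Clearly $L$ preserves good germs. We show that $L^N\circ g_\zeta\circ R_\delta$ does too.

In the rescaled coordinates $R_\delta^{\pm1}$ have derivatives bounded by $C_r$, up to order $r+1$. So $R_\delta$ sends a good germ to a graph $\varphi_1$ with $|D\varphi_1|\le2$ and $|D^l\varphi_1|\le C_r$.

The rescaled map $G=L^N\circ g_\zeta$ has derivative in $\mathcal U_N$, and its derivatives of orders $2,\dots,r+1$ are $O_N(\delta)$. By \eqref{hyp}, the relation $Y=G(X)$ can be solved locally as
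$$(X^u,Y^s)=\Xi(Y^u,X^s),$$
where $D\Xi$ has norm at most $\kappa/2$ for the maximum norms, and $D^l\Xi=O_N(\delta)$ for $2\le l\le r$. Parametrize the image of the graph by $Y^u=Y^u_0+t/\kappa$. Then
$$X^u=\Xi^u(Y_0^u+t/\kappa,\varphi_1(X^u)),\qquad Y^s=\Xi^s(Y_0^u+t/\kappa,\varphi_1(X^u)).$$
For small $\delta$, the derivatives of the right-hand sides in $(t,X^u)$ up to order $r$ are at most $C_r$, and the first derivative in $X^u$ is at most $\kappa$. By the implicit function theorem, $X^u$ and $Y^s$ have $t$-derivatives bounded by $C_r$. So does the starting point $R_\delta^{-1}(X)$. The $l$-th derivative of the image graph is thus at most $C_r\kappa^l$, which is less than $1$ for large $N$.

By (F2), the unstable leaf at a regular point is a limit of forward images of flat germs at regular points of its backward orbit. So it is good.

Now let $x,x'$ be as in (b), and let $y\in W(x',\delta/\kappa)$ in the original scale. The backward orbits of $y$ and $x'$ stay at distance $O_N(\delta)$. The support of $g_\zeta\circ R_\delta$ is at distance at least $\tau/2$ from $\T^d\setminus B$, and $B$ is at positive distance from $LB,\dots,L^{N-1}B$. So for small $\delta$ we may cut the backward orbit of $y$ at the same times as that of $x'$. At the free steps of $x'$, we have $f=L$ near the orbit of $y$. At the start of a passage of $x'$, the orbit of $y$ is at a regular point near which $f^N=L^N\circ g_\zeta\circ R_\delta$. All the estimates above hold at such points.

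The cone estimates now give $\|D\psi\|\le1$, hence $\psi(\D)\subset\D$. They also give $\|D\varphi_{x'}\|\le\kappa$ on $W(x',\delta/\kappa)$. The $n-N$ free steps only precompose the parametrization with a linear contraction of $E^u$. So the bound on the starting point gives $\|\psi\|_{C^r}\le C_r$. Finally $Df^n=L^{n-N}\cdot DG\cdot DR_\delta$, where $\|DG\|\le e^{CN}$ and the derivatives of $DG$ are $O_N(\delta)$. This gives the bound on $A^n$ and proves (b).

\subsection{Distortion}

The formula in (F2) remains valid with densities and Jacobians computed in the graph coordinates. Free steps contribute constant Jacobians. In block notation for $E^u\oplus E^s$, the logarithm of the Jacobian of a passage is
$$\log|\det(P^{uu}+P^{us}D\varphi)|+\log|\det M^{uu}|+\log\big|\det\big(I+(M^{uu})^{-1}M^{us}D\varphi_1\big)\big| .$$
By \eqref{hyp}, $\|(M^{uu})^{-1}M^{us}\|\le\kappa/2$. In the rescaled coordinates the derivative of $M$ is $O_N(\delta)$, and those of $P$, $D\varphi$ and $D\varphi_1$ are at most $C_r$. So for small $\delta$ this expression is a $C_r$-Lipschitz function of the starting point.

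At the start of the $i$-th passage before $x'$, the preimage of $W(x',\delta\kappa^{-1/4})$ has rescaled radius at most $\kappa^{i-1/4}$. Summing over $i\ge1$, the logarithm of the density varies on this ball by at most $4C_r\kappa^{3/4}$. This is less than $\log2$ for large $N$, which proves (c). $\blacksquare$

\begin{thebibliography}{99}

\bibitem{An} M. Andersson, \emph{Stably ergodic endomorphisms with positive Lyapunov exponents}, arXiv:2610.17000.

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem{BB} A. Baraviera and C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BC} P. Berger and P. Carrasco, \emph{Non-uniformly hyperbolic diffeomorphisms derived from the standard map}, Comm. Math. Phys. 329 (2014).

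\bibitem{BKRH} J. Bochi, A. Katok and F. Rodriguez Hertz, \emph{Flexibility of Lyapunov exponents}, Ergodic Theory Dynam. Systems 42 (2022); arXiv:1908.07891.

\bibitem{CS} P. Carrasco and R. Saghin, \emph{Extended flexibility of Lyapunov exponents for Anosov diffeomorphisms}, Trans. Amer. Math. Soc. 375 (2022); arXiv:2101.07089.

\bibitem{DG} J. DeWitt and A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024).

\bibitem{DE} A. Douady and C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem{GS} S. Gan and Y. Shi, \emph{Rigidity of center Lyapunov exponents and $su$-integrability}, Comment. Math. Helv. 95 (2020).

\bibitem{HP} M. Hirsch and C. Pugh, \emph{Stable manifolds and hyperbolic sets}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

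\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KS} B. Kalinin and V. Sadovskaya, \emph{On Anosov diffeomorphisms with asymptotically conformal periodic data}, Ergodic Theory Dynam. Systems 29 (2009).

\bibitem{KS2} B. Kalinin and V. Sadovskaya, \emph{Cocycles with one exponent over partially hyperbolic systems}, Geom. Dedicata 167 (2013).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. 1 (1999).

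\bibitem{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem{PT} G. Ponce and A. Tahzibi, \emph{Central Lyapunov exponent of partially hyperbolic diffeomorphisms of $\T^3$}, Proc. Amer. Math. Soc. 142 (2014); arXiv:1204.0994.

\bibitem{Ve} W. Veech, \emph{Periodic points and invariant pseudomeasures for toral endomorphisms}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem{Vi} M. Viana, \emph{Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents}, Ann. of Math. 167 (2008).

\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
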